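\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\F{\mathbb F}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\ep{\mathbf e_p}\def\av{\operatorname{av}}\def\eps{\varepsilon}
\def\vu{\mathbf u}\def\vy{\mathbf y}\def\vz{\mathbf z}\def\vg{\mathbf g}
\def\vA{\mathbf A}\def\vB{\mathbf B}\def\vN{\mathbf N}\def\vY{\mathbf Y}

\begin{document}

\title[A polynomial saving for sparse exponential sums]
{Exponential Sums with Sparse Polynomials: a Saving Polynomial in the Number of Terms}
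\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete exponential sum modulo a prime $p$, with a polynomial having $r$ monomials of arbitrary degrees, is at most $2p^{1-(\eps/2r)^C}$ in absolute value, where $C$ is an absolute constant. It is enough that one of the exponents, and its differences with the others, have greatest common divisors at most $p^{1-\eps}$ with $p-1$. This is a version of a theorem of J.~Bourgain (2005) with polynomial dependence on both parameters. The saving obtained by S.~Bhakta and I.~E.~Shparlinski (2024), under stronger conditions, decays factorially in $r$. We also give a version without any conditions on the exponents, and an application to the power generator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}
Let $p$ be a prime and let $\ep(z)=\exp(2\pi i z/p)$. For a polynomial
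\begin{equation}\label{eq:f}
f(X)=\sum_{i=1}^r a_iX^{e_i},\qquad a_1,\ldots,a_r\in\F_p^*,
\end{equation}
with distinct positive exponents, and a multiplicative character $\chi$ of $\F_p^*$, we consider
\[
S_p(f,\chi)=\sum_{x\in\F_p^*}\chi(x)\ep(f(x)).
\]
We write $S_p(f)$ when $\chi$ is principal.

For a fixed degree $d$, Mordell~\cite{Mor} saved a factor $p^{1/d}$ over the trivial bound. The Weil bound $O(dp^{1/2})$ is much stronger, but gives nothing for $d\ge p^{1/2}$. Bourgain~\cite[Theorem~1]{Bou} showed that the degree is in fact irrelevant: if
\begin{equation}\label{eq:Bou}
\gcd(e_i,p-1),\ \gcd(e_i-e_j,p-1)\le p^{1-\eps},\qquad 1\le i\ne j\le r,
\end{equation}
then $|S_p(f)|\le p^{1-\delta}$ for large $p$, with an unspecified $\delta=\delta(r,\eps)>0$. The case $r=1$ is due to Bourgain, Glibichuk and Konyagin~\cite{BGK}, and Shkredov~\cite{Shk} has made it explicit with a saving exponentially small in $1/\eps$. For explicit bounds with binomials or with special exponents, see~\cite{CoPi,ShWa}.

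For general $r$, the best published estimate that we know is that of Bhakta and Shparlinski~\cite[Section~2.1]{BhSh}. Under conditions which imply~\eqref{eq:Bou} with $\eps=7/23$, they bound $S_p(f)$ by $O_r(p^{1-\kappa_r})$ with a recursively defined $\kappa_r$. Their induction loses a factor of order $r$ at the $r$th monomial, so that
\begin{equation}\label{eq:kappa}
\kappa_r\le 1/(r-2)!,\qquad r\ge2 .
\end{equation}
Here we replace $\kappa_r$ by a fixed power of $1/r$. The new bound holds in the whole range~\eqref{eq:Bou} and beyond it, and it is uniform in $p$, $r$ and $\eps$.

The implied constants in $O$, $\ll$ and $\gg$ are absolute unless we say otherwise.

\subsection{Approach}
We do not use induction on $r$. From a large sum we construct a distribution on the ring $\F_p^r$ which is far from uniform, yet absorbs a large piece of the group $\{(x^{e_1},\ldots,x^{e_r})\}$, in the sense that adding this piece hardly increases its entropy. We then show that absorbed variables remain absorbed after multiplication by
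\begin{itemize}
\item many elements $\xi$ of the group;
\item the elements $(1-\xi)^{-1}$;
\item exponentially large integers.
\end{itemize}
This leads to an approximate additive subgroup with many multiplicative symmetries, which the sum-product phenomenon rules out. The last two items depend on a system of integer polynomials constructed in Section~\ref{sec:poly}.

Several ideas are borrowed. Splitting a pair of random variables into a sum and a fibre goes back to Ar\i kan~\cite{Ari} and to Gowers, Green, Manners and Tao~\cite{GGMT}; see also Raghavan~\cite{Rag}. Lemma~\ref{lem:BSG} is a many-summand relative of the entropic Balog--Szemer\'edi--Gowers theorem of Tao~\cite{Tao}. Lemma~\ref{lem:W} is in the spirit of~\cite{GGMT} and of Wagner~\cite{Wag}. Multiplicative symmetries are found by the sampling argument of Croot and Sisask~\cite{CrSi}, and Lemma~\ref{lem:V} uses correlation rounding as in~\cite{RaTa}. Lemma~\ref{lem:FS} is an effective statement of Fekete--Szeg\H{o} type~\cite{FeSz}. Height bounds were brought to Gauss sums by Konyagin~\cite{Kon}. For polynomially short sums of long products of complex numbers, see Garaev and Konyagin~\cite{GaKo}.

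\section{Main results}

\subsection{Exponential sums with sparse polynomials over $\F_p$}

\begin{thm}\label{thm:main}
There is an effectively computable absolute constant $C$ with the following property. Let $f$ be as in~\eqref{eq:f} and let $0<\eps\le1$. Assume that for some $k$ we have
\[
\gcd(e_k,p-1)\le p^{1-\eps}\quad\text{and}\quad \gcd(e_k-e_i,p-1)\le p^{1-\eps}\ \text{ for all } i\ne k.
\]
Then, for every multiplicative character $\chi$,
\[
|S_p(f,\chi)|\le 2p^{1-(\eps/2r)^C}.
\]
\end{thm}

\begin{rem}
Under the conditions of~\cite{BhSh}, the saving~\eqref{eq:kappa} becomes $(7r)^{-C}$. The bound is also nontrivial when $r/\eps$ grows as a small power of $\log p$.
\end{rem}

Some condition on the exponents is needed, since $X^{(p+1)/2}-X$ vanishes on the squares. The next result has no such condition. It shows that large cosets on which $f$ is constant are the only obstruction.

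\begin{thm}\label{thm:all}
Let $f$ be as in~\eqref{eq:f} and let $0<\eps\le1$. There is a subgroup $\cH\subseteq\F_p^*$ of index at most $p^{\eps/2}$ such that, for every $y\in\F_p^*$, either $f$ is constant on $y\cH$, or for every $\chi$ we have
\[
\Bigl|\sum_{x\in y\cH}\chi(x)\ep(f(x))\Bigr|\le 2\,\#\cH\, p^{-(\eps/2r)^C}.
\]
\end{thm}

\begin{rem}
By the Parseval identity, no saving larger than $\eps/2$ is possible even for monomials, so the dependence on $\eps$ has the right shape. In $r$ one would like a saving of order $1/r$, as in the bound of Mordell, or even one independent of $r$. We do not prove this. We have not computed $C$, which is large, so for small $r$ the exponents of~\cite{BhSh} remain numerically better when they apply.
\end{rem}

\subsection{Exponential sums over subgroups of $(\F_p^*)^r$}
Both results are deduced from the following one.

\begin{thm}\label{thm:group}
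There is an effectively computable absolute constant $C_0\ge1$ with the following property. Let $0<\eps\le 1$ and let $\cG$ be a subgroup of $(\F_p^*)^r$ on which each of the functions $g_i$ and $g_i/g_j$, $i\ne j$, takes at least $p^\eps$ values. Then, for all $a_1,\ldots,a_r\in\F_p^*$ and every character $\chi$ of $\cG$,
\[
\Bigl|\sum_{g\in\cG}\chi(g)\ep(a_1g_1+\cdots+a_rg_r)\Bigr|\le 2\,\#\cG\,p^{-(\eps/2r)^{C_0}}.
\]
\end{thm}

\subsection{Multidimensional distribution of the power generator}
Let $u_0\in\F_p^*$ have order $T$, let $\gcd(e,T)=1$, and put $u_n=u_{n-1}^e$. Let $\tau$ be the period of this sequence. Identifying $\F_p$ with $\{0,\ldots,p-1\}$, denote by $D_s(N)$ the discrepancy of the points $(u_n/p,\ldots,u_{n+s-1}/p)$, $1\le n\le N$.

\begin{thm}\label{thm:gen}
If $T\ge p^\eps$ and $N\le\tau$, then
\[
D_s(N)\ll (T/N)^{1/2}p^{-\frac13(\eps/16s)^{C_0}},
\]
where the implied constant depends on $s$ and $\eps$.
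\end{thm}

The corresponding bound in~\cite[Section~2.3]{BhSh} has $p$ in place of $T$ and a saving which decays factorially in $s$.

\section{Auxiliary polynomials}\label{sec:poly}

\subsection{Integer polynomials of prescribed size}
Let $\T$ be the unit circle with its probability measure. We write $\Phi_m$ for the $m$th cyclotomic polynomial and $\varphi$ for the Euler function. For a real function $\psi$ on $\T$, let $\av_m(\psi)$ be its average over the primitive $m$th roots of unity, and let $\|u\|_\psi$ be the norm of $ue^{-\psi}$ in $L^2(\T)$.

We use four classical facts.
\begin{itemize}
\item[(F1)] For a Euclidean lattice of rank $D$, the product of its last successive minimum and the first minimum of its dual is at most $D$, see~\cite{Ban}.
\item[(F2)] If $V$ is a real Lipschitz function on $\T$, the $K\times K$ Toeplitz determinant of $e^V$ is at most $\exp\bigl(K\widehat V(0)+\sum_{k\ge1}k|\widehat V(k)|^2\bigr)$. This is the strong Szeg\H{o} theorem, in which the convergence is monotone, see~\cite[Chapter~6]{Sim}.
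\item[(F3)] A nonzero algebraic number of degree $d$ which is not a root of unity has absolute logarithmic height $\gg d^{-2}$, see~\cite{Dob}.
\item[(F4)] For $m<m'$, the resultant of $\Phi_m$ and $\Phi_{m'}$ is $\pm\ell^{\varphi(m)}$ if $m'/m$ is a power of a prime $\ell$, and is $\pm1$ otherwise, see~\cite{Apo}.
\end{itemize}

\begin{lem}\label{lem:FS}
Let $B$ be a sufficiently large integer. Assume that $\psi:\T\to[-B,B]$ satisfies
\[
\psi(\bar z)=\psi(z),\qquad |\psi(z)-\psi(z')|\le B|z-z'|,\qquad \av_m(\psi)\ge-\log B
\]
for all $z,z'\in\T$ and $m\ge1$. Then, for some positive $D\le B^{O(1)}$, the lattice of integer polynomials of degree less than $D$ is generated by elements $u$ with $\|u\|_\psi\le B^{O(1)}$.
\end{lem}

\begin{proof}
Put $K=B^2$ and let $D$ be a large fixed power of $B$. A lattice of rank $D$ is generated by its vectors of length at most $D$ times its last minimum. Let $\lambda$ be a nonzero linear functional which is integral on our lattice, and let $\gamma$ be its norm. By~(F1), it suffices to show that $\gamma\ge B^{-O(1)}$. We may assume $\gamma<1/(3K)$. Since $\psi(\bar z)=\psi(z)$, the bound $|\lambda(u)|\le\gamma\|u\|_\psi$ also holds for complex $u$ of degree less than $D$.

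\emph{Step 1: $\lambda$ satisfies a recurrence.}
Letting $m\to\infty$ through primes, we get $\int\psi\ge-\log B$. By~(F2) with $V=-2\psi$, the Gram determinant of $1,z,\ldots,z^{K-1}$ is at most $\exp(2K\log B+2B^2)$. The Minkowski theorem gives a nonzero $s\in\Z[z]$ of degree less than $K$ with $\|s\|_\psi\le3K$, and we may assume $s(0)\ne0$. The integers $\lambda(z^is)$ are less than $1$ in absolute value, so they vanish. Thus $\lambda$ extends to a functional on $\Q[z]$ which vanishes on the ideal $(s)$. Let $\Gamma$ be a primitive divisor of $s$ of least degree such that $\lambda$ vanishes on $(\Gamma)$. It is not constant.

The Mahler measure of $s$ is at most $3Ke^B$, so every divisor $u$ of $s$ in $\Z[z]$ has $\|u\|_\psi\le 3K2^Ke^{2B}\le e^K$. For an irreducible factor $P$ of $\Gamma$, put $\lambda_P(u)=\lambda(u\Gamma/P)$. This is a nonzero functional on the field $\Q[z]/(P)$. For $0\le i\le D-K$, the number $\lambda_P(z^i)$ is an integer of absolute value at most $e^K$.

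\emph{Step 2: each $P$ is cyclotomic.}
Let $\alpha$ be a root of $P$, and consider the matrices $M_i=(\lambda_P(z^{i+a+b}))_{0\le a,b<\deg P}$. Since $\Q[z]/(P)$ is a field, $M_0$ is nonsingular. Take $i=K^5$. Then $\det(xM_0-M_i)$ is a nonzero integer polynomial which vanishes at $\alpha^i$ and has Mahler measure at most $K!(2e^K)^K\le \exp(2K^2)$. So $\alpha$ has height at most $2K^{-3}$, and is a root of unity by~(F3).

\emph{Step 3: the cyclotomic case.}
We now have $\Gamma=\pm\prod_m\Phi_m^{\nu_m}$, where only $m\le2K^2$ occur. Choose $m$ with $\nu_m\varphi(m)$ maximal, and put $\nu=\nu_m$. Let $\zeta$ run over the primitive $m$th roots of unity. Then
\[
\lambda_{\Phi_m}(u)=\sum_\zeta\beta_\zeta u(\zeta)
\]
with nonzero conjugate numbers $\beta_\zeta$. Since $m\beta_\zeta=\sum_{i=0}^{m-1}\lambda_{\Phi_m}(z^i)\zeta^{-i}$ is an algebraic integer, the geometric mean of the $|\beta_\zeta|$ is at least $1/m$.

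Write $\Gamma/\Phi_m=(z-\zeta)^{\nu-1}\Gamma_\zeta$. We have $\prod_\zeta|\Phi_m'(\zeta)|\le m^{\varphi(m)}$ and $\varphi(m\ell^k)\ge\varphi(m)\varphi(\ell^k)$. Hence~(F4) and the choice of $m$ give
\[
\frac1{\varphi(m)}\sum_\zeta\log|\Gamma_\zeta(\zeta)|\le\nu\Bigl(\log m+\sum_{\ell^k\mid m}\log\ell+\sum_{\ell^k\le2K^2}\frac{\log\ell}{\varphi(\ell^k)}\Bigr)\le\nu\log\frac1\rho,
\]
where $\rho\le K^{-5}$ is a suitable fixed negative power of $K$. Comparing geometric means, we find $\zeta$ with
\begin{equation}\label{eq:beta}
|\beta_\zeta|\ge (mB)^{-1}\rho^{\nu}\,\Omega,\qquad\text{where } \Omega=|\Gamma_\zeta(\zeta)|e^{-\psi(\zeta)}.
\end{equation}

Let $T$ be the least multiple of $m$ with $T\ge K^5\rho^{-2}$, and put
\[
u(z)=\Bigl(\frac1T\sum_{i=0}^{T-1}(z/\zeta)^i\Bigr)^K .
\]
Then $\lambda_{\Phi_m}(u)=\beta_\zeta$, and we may assume $D>(T+1)K$. The roots of $\Gamma_\zeta$ are at distance at least $K^{-4}$ from $\zeta$. So, for $z\in\T$ and $x=|z-\zeta|$,
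\[
\Bigl|\frac{u\Gamma}{\Phi_m}(z)\Bigr|e^{-\psi(z)}\le\Omega\, x^{\nu-1}(1+K^4x)^Ke^{Bx}\min\Bigl\{1,\frac2{Tx}\Bigr\}^K .
\]
This is at most $e^2\rho^{\nu-1}\Omega$ for $x\le\rho$, and at most $\rho^K\Omega\le\rho^{\nu-1}\Omega$ for $x>\rho$. Therefore $|\beta_\zeta|\le e^2\gamma\rho^{\nu-1}\Omega$. By~\eqref{eq:beta}, $\gamma\ge\rho/(e^2mB)$, as required.
\end{proof}

\subsection{A triangular system of polynomials}
The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. Put
\[
\Pi_j(z)=(1-z)(1-z^2)\cdots(1-z^j).
\]
The next lemma is trivial with $L=2^n$, as one sees by taking $f_j=1/g_j=(1-z)^j$. The point is that $L$ can be polynomial in $n$.

\begin{lem}\label{lem:chain}
For $n\ge2$ there are $f_j\in\Z[z]$ and $g_j\in\Pi_j^{-1}\Z[z]$, $1\le j\le n$, and a number $L$ with $n\le L\le n^{O(1)}$, such that for $i\le j$ the function $h_{ij}=g_if_j$ is an integer polynomial of degree and length at most $L$, and
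\[
h_{ii}(1)=1,\qquad (1-z)^{j-i}\mid h_{ij}.
\]
\end{lem}

\begin{proof}
We may assume that $n$ is large. Put $\rho=n^{-10}$, and for $1\le a\le n$ define
\[
\tau_a(z)=\log\max\{|1-z^a|,\rho\}+\sum_{\zeta^a=1}\max\Bigl\{0,1-\frac{|z-\zeta|}\rho\Bigr\}\log\frac1{\rho\operatorname{ord}\zeta}.
\]
Then $\tau_a(z)\ge\log|1-z^a|$. Let $\psi_j=\tau_1+\cdots+\tau_j$. We claim that
\begin{equation}\label{eq:av}
|\av_m(\psi_j)|\le8\log n,\qquad m\ge1.
\end{equation}

Let $\zeta$ have order $m\le n^8$. If $m\mid a$ then $\tau_a(\zeta)=-\log m$. Otherwise $\tau_a(\zeta)=\log|1-\zeta^a|$, and then $\av_m(\tau_a)\ge0$ since $1-\zeta^a$ is a nonzero algebraic integer. As $\prod_{a=1}^{m-1}(1-\zeta^a)=m$, each complete period of $a$ modulo $m$ contributes zero. Thus $0\le\av_m(\psi_j)\le\log m$.

For $m>n^8$, the primitive $m$th roots of unity have discrepancy $O(2^{\omega(m)}/\varphi(m))=O(n^{-4})$, where $\omega(m)$ counts the prime divisors of $m$. Also $\psi_j$ has total variation $O(n^2\log n)$ and integral $O(n^2\rho\log n)$. So~\eqref{eq:av} follows from the Koksma inequality.

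Lemma~\ref{lem:FS} therefore applies to both $\psi_j$ and $-\psi_j$, with $B=n^{13}$. Let $u$ be one of the generators which it gives for $-\psi_j$, and $w$ one of those for $\psi_i$, where $i\le j$. On $\T$ we have $|\Pi_j/\Pi_i|\le e^{\psi_j-\psi_i}$. By the Cauchy inequality,
\begin{equation}\label{eq:L1}
\int_\T|wu\,\Pi_j/\Pi_i|\le\|w\|_{\psi_i}\|u\|_{-\psi_j}\le n^{O(1)}.
\end{equation}
Hence $wu\,\Pi_j/\Pi_i$ has degree and length at most $n^{O(1)}$.

Taking $i=j$ and a generator with $w(1)\ne0$, we see that all the integers $u(1)$ are at most $n^{O(1)}$ in absolute value. They generate $\Z$, so a signed sum of at most $n^{O(1)}$ generators gives $u_j$ with $u_j(1)=1$. In the same way we obtain $w_j$ with $w_j(1)=1$. The bound~\eqref{eq:L1} remains true for $w_i$ and $u_j$, and we take $f_j=u_j\Pi_j$ and $g_j=w_j/\Pi_j$.
\end{proof}

Note that dividing a polynomial of degree at most $L$ by its factor $1-z$ multiplies its length by at most $L$.

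\subsection{Short representations of large integers}
From now on $\cR$ is the ring $\F_p^r$, with coordinatewise operations.

\begin{lem}\label{lem:rep}
There is an absolute constant $C_1$ with the following property. Let $J,k\ge2$ be integers and put $E=(kJ)^{C_1}$. Let $\cU\subseteq\cR^*$ satisfy $(\#\cU)^k>\#\cR$, and assume that $1-(u/v)^a\in\cR^*$ for all distinct $u,v\in\cU$ and $1\le a\le E$. Let $\xi$ be a ratio of two distinct elements of $\cU$. Then every integer $t$ with $|t|\le2^J$ is, in $\cR$, a sum of at most $E$ terms of the form
\[
\pm\xi^a\quad\text{or}\quad\pm\frac{\xi^aw}{u-v},\qquad |a|\le E,\quad u,v,w\in\cU,\quad u\ne v.
\]
\end{lem}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $(kJ)^{O(1)}$. Apply Lemma~\ref{lem:chain} with $n=kJ$, and write $F_j=f_{jJ}$, $G_i=g_{iJ}$ and $H_{ij}=G_iF_j$. Put $\rho=1/(2L^2)$. For $z\in\T$ with $|1-z|\le\rho$ we have
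\begin{equation}\label{eq:near}
|1-H_{ii}(z)|\le1/2,\qquad |H_{ij}(z)|\le L^{J+1}\rho^J\le2^{-J}\quad(i<j).
\end{equation}

Let $I_q$ be the set of $z\in\T$ for which $q$ is the least positive integer with $|1-z^q|\le\rho/2$. By the Dirichlet theorem, the sets $I_q$ with $q\le Q=\lceil4\pi/\rho\rceil$ partition $\T$. Let $B_q$ be the convolution of the indicator function of $I_q$ with the kernel
\[
\binom{2D}D^{-1}|1+z|^{2D}\le(2D+1)\exp(-D|1-z|^2/4).
\]
The $B_q$ are Laurent polynomials of degree at most $D$ with real coefficients, $0\le B_q\le1$ and $\sum_qB_q=1$. If $|1-z^q|>\rho$, then $z$ is at distance at least $\rho/(2Q)$ from $I_q$. So a suitable moderate $D$ gives
\begin{equation}\label{eq:far}
B_q(z)\le(4L)^{-J}\qquad\text{whenever } |1-z^q|>\rho.
\end{equation}

Let $P_{qj}$ be obtained by rounding to nearest integers the coefficients of
\[
tB_q(z)\sum_{\nu=0}^{J-1}(1-H_{jj}(z^q))^\nu .
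\]
Before rounding, this polynomial is bounded by $2^{J+1}$ where $|1-z^q|\le\rho$ and by $1$ elsewhere on $\T$, by~\eqref{eq:near} and~\eqref{eq:far}. Its product with $H_{jj}(z^q)$ differs from $tB_q(z)$ by $tB_q(z)(1-H_{jj}(z^q))^J$, which is bounded by $1$. Hence
\[
H_{ij}(z^q)P_{qj}(z)\quad(i<j)\qquad\text{and}\qquad H_{jj}(z^q)P_{qj}(z)-tB_q(z)
\]
have moderate degree and moderate maximum on $\T$, and thus moderate length.

Fix $q$. By the pigeonhole principle, there are distinct $(u_j),(v_j)\in\cU^k$ with
\[
\sum_{j=1}^kF_j(\xi^q)P_{qj}(\xi)(u_j-v_j)=0 .
\]
Let $i$ be the first index with $u_i\ne v_i$, and put $R_q(z)=H_{ii}(z^q)P_{qi}(z)$. For large $C_1$ the element $G_i(\xi^q)\in\cR$ is defined. Multiplying by it, we get
\[
R_q(\xi)=-\sum_{j>i}H_{ij}(\xi^q)P_{qj}(\xi)\frac{u_j-v_j}{u_i-v_i},
\]
which is a moderate sum of terms of the second kind. Finally, $t-\sum_qR_q(z)$ is an integer Laurent polynomial of moderate degree and length. Its value at $\xi$ is a moderate sum of terms of the first kind.
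\end{proof}

\section{Entropy estimates}

\subsection{Preliminaries}
Put $M=p^r=\#\cR$ and let $\lg$ be the logarithm to base $M$. Entropy $H$ and mutual information $I$ are taken to this base, so that $H(X)\le1$ for $\cR$-valued $X$. We use the same letter for a random variable and its distribution. Summands are independent unless a joint distribution is specified, and $X^{*n}$ is the sum of $n$ independent copies of $X$. Define
\[
\Delta(X;Z)=H(X+Z)-H(Z)=I(X;X+Z).
\]

A \emph{source} is a random distribution on $\cR$, taking finitely many values. Operations on sources are applied to independent samples, and $H$ and $\Delta$ denote averages over these samples. A source $Z$ is \emph{symmetric} if $-Z$ and $Z$ are the same source. The source $X\wedge X'$ is the conditional distribution of $X$ given the random value of $X-X'$. It is a translate of the conditional distribution of $X'$. For uniform distributions on subgroups, $+$ and $\wedge$ correspond to the sum and the intersection.

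\begin{lem}\label{lem:ent}
For any sources and any $b\in\cR$ we have
\begin{gather}
\Delta(X;Z+Z')\le\Delta(X;Z),\qquad\Delta(bX;bZ)\le\Delta(X;Z),\label{eq:mono}\\
\Delta(X+X';Z)=\Delta(X';Z)+\Delta(X;Z+X')\le\Delta(X;Z)+\Delta(X';Z),\label{eq:sum}\\
\Delta(X;Z)\le\Delta(X;X')+\Delta(X';Z),\label{eq:tri}\\
\Delta(X\wedge X';Z)\le\min\{\Delta(X;Z),\Delta(X';Z)\},\label{eq:meet1}\\
\Delta(Z;X\wedge X')\le\Delta(Z;X)+\Delta(Z;X'),\label{eq:meet2}\\
\Delta(X;X^{*n})\le1/n,\qquad\Delta(-X;Z)\le3\Delta(X;Z)^{1/2}.\label{eq:pow}
\end{gather}
If $Z$ is symmetric and $Z^{\wedge n}=Z\wedge\cdots\wedge Z$, then
\begin{equation}\label{eq:sym}
H(X\wedge Z)=H(X)-\Delta(X;Z),\qquad\Delta(Z^{\wedge n};Z)\le1/n.
\end{equation}
If $X_1,\ldots,X_k$ have an arbitrary joint distribution, then
\begin{equation}\label{eq:dep}
\Delta(X_1+\cdots+X_k;Z)\le3\sum_{i=1}^k\Delta(X_i;Z)^{1/2}.
\end{equation}
Finally, conditioning $X$ on a random variable $W$ decreases $\Delta(X;Z)$, on average, by an amount between $0$ and $H(W)$.
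\end{lem}

\begin{proof}
The last claim is immediate and implies~\eqref{eq:meet1}. Data processing gives~\eqref{eq:mono}, and hence~\eqref{eq:sum}. Since $\Delta(X;Z)\le\Delta(X+X';Z)$, we also get~\eqref{eq:tri}. The left side of~\eqref{eq:meet2} equals $H(Z+X,Z+X')-H(X)-H(X')$, so this inequality follows from subadditivity.

The numbers $\Delta(X;X^{*n})$ are nonincreasing in $n$ and their sum telescopes to at most $1$. This proves the first part of~\eqref{eq:pow}. The identity in~\eqref{eq:sym} holds because $H(X\wedge Z)=H(X)+H(Z)-H(X-Z)$. The inequality in~\eqref{eq:sym} then follows by telescoping in the same way.

The entropic Ruzsa triangle inequality~\cite{Tao} states that
\[
H(Z-X)+H(X')\le H(Z+X')+H(X+X').
\]
With $X'=X^{*n}$ it gives $\Delta(-X;Z)\le n\Delta(X;Z)+1/n$, and we optimise in $n$.

For~\eqref{eq:dep}, take $Z_i=X_i^{*n_i}$ independent of each other and of $(X_i)$. By data processing and subadditivity,
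\[
\Delta\Bigl(\sum_i X_i;\sum_i Z_i\Bigr)\le I\bigl((X_i)_i;(X_i+Z_i)_i\bigr)\le\sum_i\Delta(X_i;Z_i)\le\sum_i1/n_i .
\]
By~\eqref{eq:tri} and~\eqref{eq:sum}, the left side of~\eqref{eq:dep} is at most $\sum_i(1/n_i+n_i\Delta(X_i;Z))$, and we optimise again.
\end{proof}

\subsection{From almost independent to independent summands}
The \emph{deficiency} of a distribution $X$ on a finite set $\cS$ is $\lg\#\cS-H(X)$.

\begin{lem}\label{lem:BSG}
Let $\cA\subseteq\cR$ and $m=2^s$, and let $(Y_1,\ldots,Y_m)$ have deficiency $\kappa$ on $\cA^m$. Then there is a random pair of distributions, $Y$ on $\cA$ and $N$ on $\cR$, such that the expected deficiency of $Y$ is at most $m\kappa$, and
\[
\E H(Y+N)\le H(Y_1+\cdots+Y_m),\qquad \E\,\Delta(Y;N)^{1/2}\le(\sqrt3/2)^s .
\]
\end{lem}

\begin{proof}
A \emph{state} consists of a distribution on $\cA^{2^j}$ and a distribution $N$ on $\cR$. Let $X$ be the sum of the $2^j$ entries. To the state we attach its deficiency $\kappa$ and the numbers $b=H(X+N)$ and $\lambda=\Delta(X;N)$. We start with $j=s$ and $N=0$, and describe a random step which lowers $j$ by one.

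Split the tuple into halves $\vA$ and $\vB$, with sums $A$ and $B$. Let $\vA_1,\vA_2$ be conditionally independent copies of $\vA$ given $\vB$, with sums $A_1,A_2$. Let $N_1,N_2$ be independent copies of $N$. With probability $1/2$ each, we pass to one of the following:
\begin{itemize}
\item[$(+)$] the distributions of $\vA_1$ and of $N_1-N_2-A_2$, given the value of $\vB$;
\item[$(-)$] the distributions of $\vB$ and of $N_1$, given the values of $\vA_1$, $\vA_2$ and $N_1-N_2$.
\end{itemize}
Write $\kappa^\pm,b^\pm,\lambda^\pm$ for the expected parameters in these two cases.

We have $\kappa^+\le\kappa$. Also $\kappa^-\le2\kappa$, because
\[
H(\vB\mid\vA_1,\vA_2)=H(\vA,\vB)+H(\vA\mid\vB)-H(\vA_1,\vA_2).
\]
Next, we apply the chain rule to the pair $(A_1+B+N_1,\,A_2+B+N_2)$, revealing its difference first, and then condition further. This gives
\begin{equation}\label{eq:key}
\begin{split}
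2b\ge{}& H(A_1-A_2+N_1-N_2\mid\vB)\\
&+H(B+N_1\mid\vA_1,\vA_2,N_1-N_2)=b^++b^- .
\end{split}
\end{equation}
Subtracting $2H(N)=H(N_1-N_2)+H(N_1\mid N_1-N_2)$, we obtain
\[
2\lambda\ge\E\,\Delta(A_1-A_2;N_1-N_2)+\lambda^-,
\]
where $A_1$ and $A_2$ are conditioned on $\vB$. As $N_1-N_2$ is symmetric, \eqref{eq:sum} and~\eqref{eq:mono} show that the first term on the right is
\[
\E\,\Delta(A_1;N_1-N_2)+\lambda^+\ge2\lambda^+ .
\]
Thus $2\lambda^++\lambda^-\le2\lambda$, and the Cauchy inequality yields
\[
\tfrac12\bigl(\sqrt{\lambda^+}+\sqrt{\lambda^-}\bigr)\le\tfrac{\sqrt3}2\sqrt\lambda .
\]
The result follows after $s$ steps.
\end{proof}

\subsection{Concentrating a family of approximate subgroups}

\begin{lem}\label{lem:W}
Let $V$ be a symmetric distribution, let $\cV\subseteq\cR^*$ be nonempty, and let $s\ge1$. There are $n\le16^s$ and an expression $X(\vu)$, formed with $+$ and $\wedge$ from $u_1V,\ldots,u_nV$, each used once, such that
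\begin{gather*}
\E\,\Delta(uV;X(\vu))\le2^{-s},\\
\E\,\Delta(X(\vu);X(\vu'))\le(10/11)^s+44\cdot16^s\Delta(V;V),
\end{gather*}
where $u\in\cV$ and $\vu,\vu'\in\cV^n$ are independent and uniform.
\end{lem}

\begin{proof}
We start with $X=u_1V+\cdots+u_{4^s}V$. For it, the first expectation is at most $4^{-s}$ by~\eqref{eq:pow}. Let $X_1,X_2,\ldots$ be copies of the current expression $X$ with independent arguments. At each of $s$ steps we replace $X$ by one of
\[
X_1+X_2,\qquad X_1\wedge X_2,\qquad Q=(X_1\wedge X_3)+(X_2\wedge X_4).
\]
The first expectation at most doubles at each step, which gives the first bound. Put $\alpha=16^s\Delta(V;V)$. By~\eqref{eq:mono}--\eqref{eq:meet2}, the quantity $\Delta(X;X)$ is subadditive under both operations. So $\Delta(X(\vu);X(\vu))\le\alpha$ for every $\vu$ at all stages.

Let $\cD$ be the second expectation for $X$, and let $\cD_1,\cD_2,\cD_3$ be its values for the three candidates. Put $P=(X_1+X_2)\wedge(X_3+X_4)$. By~\eqref{eq:mono}--\eqref{eq:meet2} again,
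\[
\Delta(Q;P)\le4\alpha,\qquad\Delta(X_1\wedge X_4;P)\le2\alpha,\qquad\Delta(Q;X_2+X_3)\le2\alpha .
\]
By~\eqref{eq:sym}, $\E H(P)=\E H(X)+\cD-\cD_1$ and $\E H(Q)=\E H(X)-\cD+\cD_2$. Since $\Delta(P;Q)=\Delta(Q;P)+H(P)-H(Q)$, the number $\beta=\E\,\Delta(P;Q)$ satisfies
\[
\beta\le2\cD-\cD_1-\cD_2+4\alpha .
\]
By~\eqref{eq:tri}, $\E\,\Delta(X_1\wedge X_4;X_2+X_3)\le\beta+4\alpha$. Hence a copy $Q'$ of $Q$ with fresh arguments has $\E\,\Delta(Q';P)\le4(\beta+4\alpha)$, by~\eqref{eq:sum} and~\eqref{eq:meet2}. So $\cD_3\le5\beta+16\alpha$, and
\[
5\cD_1+5\cD_2+\cD_3\le10\cD+36\alpha .
\]
Thus one candidate has $\cD_i\le\frac{10}{11}\cD+4\alpha$. Choosing it at each step gives the second bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:group}}

\subsection{Preliminaries}
Put $\vartheta=\eps/r$, so that $p^\eps=M^\vartheta$, and let $\delta=(\vartheta/2)^{C_0}$. Assume that the bound fails. Then $p^\delta>2$, so $\lg2<\delta$.

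We call a quantity \emph{negligible} if it is at most $\delta^c$, where $c>0$ is an absolute constant independent of $C_0$. The value of $c$ decreases a bounded number of times during the proof, each assertion being uniform in the objects to which it refers. We choose $C_0$ at the end. In particular, a negligible quantity stays negligible when it is multiplied by $(2/\vartheta)^{O(1)}$, and $\lg(1/\delta)$ is negligible. We call $\cS\subseteq\cG$ \emph{dense} if $\lg(\#\cG/\#\cS)$ is negligible.

\begin{lem}\label{lem:start}
There are a symmetric distribution $Y$ of negligible deficiency on $\cG\cup(-\cG)$, and a distribution $N$, such that $\Delta(Y;N)$ is negligible and
\begin{equation}\label{eq:N}
H(N)\le1-\vartheta/4 .
\end{equation}
\end{lem}

\begin{proof}
For $x\in\cR$, let $F(x)$ be the average of $\ep(\sum_ia_ig_ix_i)$ over $g\in\cG$. By the Parseval identity, $\sum_x|F(x)|^2\le M^{1-\vartheta}$. Let $m$ be the largest power of $2$ not exceeding $\delta^{-1/3}$.

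The absolute value of our sum does not change if $(a_i)$ is multiplied by an element of $\cG$. Expanding its $m$th power and averaging over these multipliers, we get
\[
2M^{-m\delta}\le\E\,|F(y_1-y_2+\cdots+y_{m-1}-y_m)|
\]
for independent uniform $y_i\in\cG$. So the alternating sum lies in $\cS=\{x:|F(x)|\ge M^{-m\delta}\}$ with probability at least $M^{-m\delta}$. Moreover $\lg\#\cS\le1-\vartheta+2m\delta\le1-\vartheta/2$.

Conditioned on this event, $(y_1,-y_2,\ldots,-y_m)$ has deficiency at most $2m\delta$ on $(\cG\cup(-\cG))^m$. In Lemma~\ref{lem:BSG} we then have $\E H(N)\le1-\vartheta/2$, so~\eqref{eq:N} holds with probability at least $\vartheta/4$. By the Markov inequality, some outcome satisfies~\eqref{eq:N} and has negligible deficiency and negligible $\Delta(Y;N)$. Finally we multiply $Y$ by a random sign. This preserves these properties, by~\eqref{eq:pow} and the last claim of Lemma~\ref{lem:ent}.
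\end{proof}

From now on we write $\cG$ for the group $\cG\cup(-\cG)$, which satisfies the same conditions. Let $\vN$ be the symmetric source $y^{-1}N$, where $y$ is sampled from $Y$, and put
\[
\|X\|=\Delta(X;\vN).
\]
Note that $\|-X\|=\|X\|$. We say that the elements $b$ of some subset of $\cR$ are \emph{tame} if, for an absolute constant $c>0$,
\[
\|bX\|\ll(\|X\|+\delta)^c\qquad\text{for all distributions }X .
\]
Products of boundedly many tame elements are tame.

\subsection{Tame elements}

\begin{lem}\label{lem:tame}
There are an integer $A\le1/\delta$ with $1/A$ negligible, and a dense set $\cV\subseteq\cG$ containing $1$, such that the elements $(u/v)^a$ with $u,v\in\cV$ and $|a|\le A$ are tame. There is also a distribution $Y_0$ of negligible deficiency on $\cG$ with negligible $\|Y_0\|$.
\end{lem}

\begin{proof}
Let $\eta=\delta^c\ge\delta$ bound both $\Delta(Y;N)$ and the deficiency of $Y$, and put $A=\lfloor\eta^{-1/4}\rfloor$. For $n\le A$, call $\vy\in\cG^n$ \emph{good} if
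\[
\Delta(y_1^{-1}N\wedge\cdots\wedge y_n^{-1}N;\vN)\le\frac4n\quad\text{and}\quad\sum_{i=1}^n\Delta(\vN^{\wedge n^2};y_i^{-1}N)\le\frac4n .
\]
By~\eqref{eq:sym} and the Markov inequality, a tuple of independent samples from $Y$ is good with probability at least $1/2$. Such a tuple has deficiency at most $n\eta$, so the good tuples have density at least $M^{-2n\eta-2\lg2}\ge M^{-4A\eta}$ in $\cG^n$. For good $\vy$ and every $X$, \eqref{eq:tri} and~\eqref{eq:meet2} give
\begin{equation}\label{eq:good}
\|X\|-4/n\le\sum_{i=1}^n\Delta(y_iX;N)\le n^3\|X\|+4/n .
\end{equation}
Hence, if $\vy$ and $b\vy$ are both good, then $\|bX\|\le n^3\|X\|+8/n$.

Choose independent uniform $\vz_{a,n}\in\cG^n$ for $1\le a,n\le A$. Let $\cV$ be the set of $v\in\cG$ for which all the tuples $v^a\vz_{a,n}$ are good. Its expected density is at least $M^{-4A^3\eta}$, so it is dense for some choice. For $b=(u/v)^a$ with $u,v\in\cV$ and $1\le|a|\le A$, we obtain
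\[
\|bX\|\le\min_{n\le A}\,(n^3\|X\|+8/n)\ll\|X\|^{1/4}+1/A .
\]
Dividing $\cV$ by one of its elements, we ensure that $1\in\cV$.

Now take $n=A$. Let $\vy$ consist of independent samples from $Y$, let $v\in\cG$ be uniform and independent of $\vy$, and put $\vz=v^{-1}\vy$. Let $Y_\vz$ be the distribution of $v$ given $\vz$. Its expected deficiency is at most $n\eta$. Since $z_iY_\vz$ is the distribution of $y_i$ given $\vz$, we also have $\E\sum_i\Delta(z_iY_\vz;N)\le n\eta$. So in some outcome $\vy$ is good and both quantities are at most $6n\eta$. We put $Y_0=v^{-1}Y_\vz$. Then $y_iY_0=z_iY_\vz$, and $\|Y_0\|$ is negligible by~\eqref{eq:good}.
\end{proof}

At most $rA^2p^{-\eps}\#\cG$ elements of $\cG$ have a coordinate of order at most $A$. So we can choose greedily a set $\cU\subseteq\cV$ with
\begin{equation}\label{eq:U}
\#\cU\ge M^{\vartheta/2},\qquad 1-(u/v)^a\in\cR^*\quad(u\ne v\in\cU,\ 1\le a\le A).
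\end{equation}

\begin{lem}\label{lem:div}
The elements $(1-\xi)^{-1}$, where $\xi$ is a ratio of two distinct elements of $\cU$, are tame.
\end{lem}

\begin{proof}
Put $x=\|X\|+\delta$ and $Z=(1-\xi)^{-1}X$. Apply Lemma~\ref{lem:chain} with some $n$ for which $L\le A$. Let $h\in\Z[z]$ have degree at most $L$ and length $O(L)$, and let $h(1)=0$. Dividing $h$ by $1-z$ and using Lemma~\ref{lem:tame} and~\eqref{eq:dep}, we get
\begin{equation}\label{eq:hZ}
\|h(\xi)Z\|\ll L^2x^c .
\end{equation}

Let $Z_1,\ldots,Z_n$ be independent copies of $Z$. We have the telescoping sum
\[
\sum_{i=1}^n\Delta\Bigl(f_i(\xi)Z;\sum_{j>i}f_j(\xi)Z_j\Bigr)=H\Bigl(\sum_{j=1}^nf_j(\xi)Z_j\Bigr)\le1 .
\]
Choose $i$ whose term is at most $1/n$, and multiply both of its arguments by $g_i(\xi)$. By~\eqref{eq:mono}--\eqref{eq:tri} and~\eqref{eq:hZ},
\[
\|h_{ii}(\xi)Z\|\le\frac1n+\sum_{j>i}\|h_{ij}(\xi)Z\|\ll\frac1n+nL^2x^c .
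\]
Since~\eqref{eq:hZ} also applies to $1-h_{ii}$, we see from~\eqref{eq:dep} that $\|Z\|^2\ll1/n+nL^2x^c$. It remains to take $n=\lfloor x^{-c'}\rfloor$ with a sufficiently small absolute constant $c'>0$. The condition $L\le A$ then holds because $x\ge\delta$, and the claim is trivial if $n<2$.
\end{proof}

We now apply Lemma~\ref{lem:rep} to $\cU$, with $k=\lceil3/\vartheta\rceil$ and with $J$ such that $(kJ)^{C_1}\le A$. As $w/(u-v)=(w/u)(1-v/u)^{-1}$, all the terms in that lemma are tame. By~\eqref{eq:dep}, $\|tY_0\|\ll(kJ)^{C_1}\delta^c$ for $|t|\le2^J$, where $c$ does not depend on $J$. Taking for $J$ the integer part of a small fixed power of $1/\delta$, we conclude that
\begin{equation}\label{eq:int}
1/J\quad\text{and}\quad J^4\max_{t\in\Z,\ |t|\le2^J}\|tY_0\|\quad\text{are negligible.}
\end{equation}

\subsection{Constructing an approximate subgroup}
Fix $j\le r$, and let $\pi_j$ be the projection of $\cR$ onto its $j$th coordinate axis $\cR_j$.

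\begin{lem}\label{lem:V}
There is a symmetric distribution $V$ such that $\Delta(V;V)$ and $\|V\|$ are negligible and $H(\pi_jV)\ge\vartheta/32$.
\end{lem}

\begin{proof}
Let $m=J^4$, and let $\vY$ consist of $m$ independent copies of $Y_0$. A \emph{query of level} $s$ is a pair $(\vg,\vg\cdot\vY)$, where $\vg\in\Z^m$ is freshly sampled, with independent entries which are binomial with parameters $2^s$ and $1/2$. A \emph{round} consists of one query of each level $s=0,\ldots,J$.

Rounds are independent and identically distributed given $\vY$, and each reveals at most $J+1$ units of information about $\vY$. The information revealed by round $i+1$ exceeds that revealed by round $i+2$ by exactly the mutual information of these two rounds given the first $i$. So this mutual information is at most $2/J$ for some $i<J^2$. Let $\cO$ denote the data of the first $i$ rounds.

Put $h_s=H(\vg\cdot\vY\mid\vg,\cO)$ for a query of level $s$. Since $0\le h_s\le1$, there is $s<J$ with $h_{s+1}-h_s\le1/J$. Let $(\vg,X)$ and $(\vg',X')$ be two new queries of level $s$. Then $(\vg+\vg',X+X')$ is a query of level $s+1$. Thus, conditionally on $(\vg,\vg',\cO)$,
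\[
H(X)=H(X')=h_s,\qquad H(X+X')=h_{s+1},\qquad I(X;X')\le2/J .
\]
Keep this conditioning, and let $X_1,X_2$ be conditionally independent copies of $X$ given $X'$. As in~\eqref{eq:key},
\begin{align*}
2h_{s+1}&\ge H(X_1-X_2\mid X')+H(X'\mid X_1,X_2)\\
&\ge H(X_1-X_2\mid X')+h_s-4/J .
\end{align*}
Let $W$ be the distribution of $X$ given $(X',\vg,\vg',\cO)$. Since $\E H(W)\ge h_s-2/J$, we get $\E\,\Delta(-W;W)\le8/J$, where both arguments come from the same outcome. Also $\E\|W\|$ is negligible, by~\eqref{eq:sum} and~\eqref{eq:int}.

Next we estimate $H(\pi_jW)$. As $Y_0$ has negligible deficiency, $H(\pi_jY_0)\ge0.9\vartheta$. The data $(\cO,\vg',X')$ reveal at most $2J^3\le0.2\vartheta m$ units of information about $\vY$. A fresh vector $\vg$ avoids a given proper subspace of $\F_p^m$ with probability at least $1/2$. So, by the Markov inequality, the vectors of $8m$ fresh queries of level $s$ span $\F_p^m$ with probability at least $3/4$. When they do, the $j$th coordinates of the answers determine $\pi_j\vY$. By subadditivity,
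\[
8m\,\E H(\pi_jW)\ge\tfrac34\cdot0.7\,\vartheta m\ge\vartheta m/2 .
\]
Hence $H(\pi_jW)\ge\vartheta/32$ with probability at least $\vartheta/32$. We fix such an outcome with negligible $\Delta(-W;W)$ and $\|W\|$, and let $V$ be the difference of two independent copies of $W$. Then $\Delta(V;V)\le2\Delta(-W;W)$ and $\|V\|\le2\|W\|$.
\end{proof}

\subsection{Using the sum-product phenomenon}

\begin{lem}\label{lem:allb}
The quantities $\|bV\|$, $b\in\cR_j$, are negligible.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:W} to $V$ and $\cV$, with $2^s$ of the order of a small fixed power of $1/\delta$. We choose this power so small that both bounds of that lemma, as well as $n\lg(\#\cG/\#\cV)$ and $n\max_{u\in\cV}\|uV\|$, are negligible.

By the Markov inequality, there are a source $T=X(\vu_0)$ with $\vu_0\in\cV^n$, an element $u\in\cV$, and a set $\cS$ containing at least half of $\cV^n$, such that
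\[
\Delta(uV;T),\qquad\Delta(T;X(\vu)),\qquad\Delta(X(\vu);T)\qquad(\vu\in\cS)
\]
are negligible. By~\eqref{eq:sum} and~\eqref{eq:meet1}, so is $\|T\|$.

Averaging over the orbits of the diagonal action of $\cG$ on $\cG^n$, we find $\vu_1\in\cS$ for which $\cW=\{w\in\cG:w\vu_1\in\cS\}$ is dense. Note that $1\in\cW$. Put $\sigma(b)=\Delta(bT;T)$. Since $X(w\vu_1)=wX(\vu_1)$, it follows from~\eqref{eq:tri} that $\sigma$ is negligible on $\cW$. Furthermore,
\begin{equation}\label{eq:ring}
\sigma(bb')\le\sigma(b)+\sigma(b'),\qquad\sigma(b\pm b')\le\sigma(b)+\sigma(b')+2\sigma(1).
\end{equation}
The first inequality follows from~\eqref{eq:tri} and~\eqref{eq:mono}. For the second, $T$ is symmetric, and $\Delta((b\pm b')T;T+T)\le\sigma(b)+\sigma(b')$ as in the proof of~\eqref{eq:dep}, while $\Delta(T+T;T)\le2\sigma(1)$.

Let $\cF_L$ be the set of values of formulas in $+,-,\times$ with at most $L$ occurrences of elements of $\cW$. Since $\cW$ is dense, each of the functions $w_i$ and $w_i/w_j$, $i\ne j$, takes at least $p^{\eps/2}$ values on it. By a theorem of Glibichuk and Konyagin~\cite{GlKo}, for every $\cA\subseteq\F_p$ we have
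\[
\#(\cA\cA+\cA\cA+\cA\cA-\cA\cA-\cA\cA-\cA\cA)\gg\min\{(\#\cA)^2,p\}.
\]
We apply this $O(\log(2/\eps))$ times and then use the Cauchy--Davenport theorem. It follows that $\cF_L$ projects onto $\F_p$ in every coordinate, for some $L\le(2/\eps)^{O(1)}$.

Let $i\ne j$. We claim that some $b\in\cF_{3L}$ has $b_i=0$ and $b_j\ne0$. Otherwise $b_i\mapsto b_j$, for $b\in\cF_L$, would be a well-defined additive map of $\F_p$ fixing $1$. It would be the identity, which is impossible because $w_i/w_j$ is not constant on $\cW$. Multiplying these $r-1$ elements together and by an arbitrary element of $\cF_L$, we get $\cR_j\subseteq\cF_{3rL}$.

By~\eqref{eq:ring}, $\sigma$ is therefore negligible on $\cR_j$. Finally,
\[
\|buV\|\le\Delta(uV;T)+\sigma(b)+\|T\|,
\]
and $u\cR_j=\cR_j$.
\end{proof}

\subsection{Concluding the proof}
Call a value of $\pi_jV$ \emph{light} if its probability is at most $M^{-\vartheta/100}$. Since $H(\pi_jV)\ge\vartheta/32$, the light values have total probability at least $\vartheta/100$. Let $W$ be $\pi_jV$ conditioned to be light. Each value of $W$ has probability at most $M^{-\vartheta/200}$. For every $t\in\F_p$, the quantity $\|tW\|\le(100/\vartheta)\|t\pi_jV\|$ is negligible by Lemma~\ref{lem:allb}.

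Take $k=\lceil200/\vartheta\rceil$ independent copies $W_i$ of $W$. On average over $t_1,\ldots,t_k\in\F_p$, two independent copies of $t_1W_1+\cdots+t_kW_k$ coincide with probability at most $1/M+1/p\le2/p$. So for some choice of the $t_i$ this sum is a random variable $Z_j$ on $\cR_j$ with $H(Z_j)\ge1/r-\delta$ and with negligible $\|Z_j\|$.

We do this for each $j$ and put $Z=Z_1+\cdots+Z_r$. Then $\|Z\|$ is negligible. However, by~\eqref{eq:N},
\[
\|Z\|\ge H(Z)-H(N)\ge\vartheta/4-r\delta .
\]
This is a contradiction when $C_0$ is large enough. All the constants used are effective, and Theorem~\ref{thm:group} follows. \qed

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:all} and~\ref{thm:gen}}

\subsection{Proof of Theorem~\ref{thm:all}}
Put $e_0=0$ and start with $\cH=\F_p^*$. Suppose that some $x^{e_i-e_j}$, $0\le i<j\le r$, is nonconstant on $\cH$ but takes fewer than $p^{\eps/2r}$ values there. Then we replace $\cH$ by the kernel of this map. Each such step reduces the number of distinct functions among $x^{e_0},\ldots,x^{e_r}$ on $\cH$. So we stop after at most $r$ steps, with a subgroup of index at most $p^{\eps/2}$.

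In $f(yx)$, $x\in\cH$, we collect the monomials which coincide on $\cH$ and discard those whose coefficient becomes zero. If no nonconstant monomial remains, then $f$ is constant on $y\cH$. Otherwise, the remaining nonconstant monomials map $\cH$ onto a group satisfying the conditions of Theorem~\ref{thm:group}, with $\eps/2r$ in place of $\eps$. If $\chi$ is nontrivial on the kernel of this map, then the sum vanishes. If not, Theorem~\ref{thm:group} applies. Since $\eps/4r^2\ge(\eps/2r)^2$, we can take $C=2C_0$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume $p^{\eps/2}>2$, as otherwise the bound is trivial. The subgroup $\cH$ of Theorem~\ref{thm:all} then has order greater than $p^{1-\eps}$. So the character $x^{e_k}$ of $\cH$ is nontrivial and differs from all the other $x^{e_i}$. By the linear independence of characters, $f$ is not constant on any coset of $\cH$, and it remains to sum over the cosets. \qed

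\subsection{Proof of Theorem~\ref{thm:gen}}
Here the implied constants depend on $s$ and $\eps$. We may assume that $p$ is large and that $N\ge p^{3\eps/4}$, as otherwise the bound is trivial. Let
\[
F(X)=\sum_{j=0}^{s-1}b_jX^{e^j},\qquad \Sigma=\sum_{n=1}^N\ep(F(u_n)),
\]
where the $b_j\in\F_p$ are not all zero, and let $\cH$ be the group generated by $u_0$. Put $K=\lceil p^{\eps/4}\rceil$. We average over the shifts $n\mapsto n+k$, $1\le k\le K$, and apply the Cauchy inequality. As $u_1,\ldots,u_N$ are distinct elements of $\cH$, this gives
\[
|\Sigma|^2\ll K^2+\frac N{K^2}\sum_{k,l=1}^K\Bigl|\sum_{x\in\cH}\ep\bigl(F(x^{e^k})-F(x^{e^l})\bigr)\Bigr| .
\]

The order of $e$ modulo $T$ is $\tau$, so its order modulo a divisor $d$ of $T$ is at least $\tau d/T$. Hence
\[
T/\gcd(e^h-1,T)\ge\tau/h\ge p^{\eps/4},\qquad 1\le h\le K+s .
\]
So Theorem~\ref{thm:group}, with $\eps/4$ and at most $2s$ monomials, applies to the inner sum whenever $|k-l|\ge s$. Estimating the other $O(K)$ sums trivially, we obtain $|\Sigma|^2\ll NTp^{-(\eps/16s)^{C_0}}$. The Koksma--Sz\"usz inequality~\cite[Theorem~1.21]{DrTi} gives
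\[
D_s(N)\ll p^{-1}+N^{-1}(\log p)^s\max_F|\Sigma|,
\]
and the result follows. \qed

\end{document}
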